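\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\FF{\mathbb{F}}
\newcommand\OO{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title{Betti numbers that occur only in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every positive characteristic, we exhibit smooth projective threefolds whose $\ell$-adic Betti numbers are those of no compact K\"ahler manifold. Thus the Betti numbers alone can prevent a variety from lifting to characteristic zero.
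\end{abstract}

\maketitle

\section*{Introduction}

Fix distinct primes $p$ and $\ell$. The Betti numbers of a smooth projective variety $X$ over $\overline{\FF}_p$ are the dimensions $b_i(X)$ of its $\QQ_\ell$-cohomology groups. They do not depend on $\ell$ \cite{WeilI}. We call $(b_0(X),b_1(X),\dots)$ the \emph{Betti vector} of $X$. Our aim is to prove:

\begin{theorem}\label{thm:main}
For every prime $p$, there is a smooth projective threefold $X$ over $\overline{\FF}_p$, defined over $\FF_p$, whose Betti vector is not that of any compact K\"ahler manifold. No smooth projective variety over $\overline{\FF}_p$ with this Betti vector lifts to characteristic $0$. For each $p$, infinitely many Betti vectors arise in this way.
\end{theorem}

For instance, when $p=3$ one such vector is
\[
(1,\ 44,\ 2,\ 80,\ 2,\ 44,\ 1).
\]
We say that a variety over $\overline{\FF}_p$ lifts to characteristic $0$ if it is the special fiber of a proper flat scheme over a discrete valuation ring of mixed characteristic with residue field $\overline{\FF}_p$. The ring may be ramified, and the lift is not assumed to be projective.

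The construction problem for Betti numbers asks which vectors are realized by smooth projective varieties; see \cite{Simpson,Schreieder} for the complex case. The classical restrictions over $\CC$ are Poincar\'e duality, the Lefschetz inequalities, and the evenness of the Betti numbers of odd degree. By Deligne's hard Lefschetz theorem \cite{WeilII}, all of them hold in characteristic $p$ too. This leaves open whether the answer to the construction problem depends on the characteristic.

\begin{question}\label{q:main}
Does every smooth projective variety in characteristic $p$ have the same Betti numbers as some smooth complex projective variety?
\end{question}

Theorem~\ref{thm:main} answers Question~\ref{q:main} in the negative for every $p$. It does so in the smallest possible dimension, since the answer is positive for curves and surfaces (Remark~\ref{rem:surfaces}). It also yields zeta functions over finite fields that belong to no liftable variety (Corollary~\ref{cor:zeta}).

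\subsection*{Previous work on topological and numerical obstructions}\;

Many non-liftable varieties have been found since Serre's example \cite{Serre61}, but we know of none whose Betti vector has been shown not to occur over $\CC$.

Hirokado's Calabi--Yau threefold \cite{Hirokado} has $b_3=0$, and for this reason it does not lift. That argument needs the triviality of the canonical bundle: the Betti vector itself is that of a blow-up of $\PP^3_\CC$ at finitely many points.

Hodge numbers have long been known to behave differently in characteristic $p$, where Hodge symmetry can fail \cite{Serre58}. However, they may jump under specialization, and the symmetry already fails for liftable surfaces \cite{vDdB-Hodge}. Betti numbers do not jump. On the $\ell$-adic side, a further complex restriction, Hirzebruch's signature theorem, has recently been extended to characteristic $p$ by P\'al \cite{Pal}.

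The obstructions to lifting that have been drawn from \'etale topology use finer invariants. Those of van Dobben de Bruyn \cite{vDdB-dominate} and Esnault--Srinivas--Stix \cite{ESS} involve the fundamental group. The closest result to ours is due to Hu and Zhang \cite{HZ}, who construct a simply connected variety whose $\ell$-adic cohomology ring cannot be defined over $\QQ$. Their obstruction lies in the cup product: the same sequence of blow-ups can be performed over $\CC$ with the centers in a different position, and it produces the same Betti numbers. Our examples are not simply connected, but the obstruction uses only the dimensions of the cohomology groups.

\subsection*{Sketch of the construction}\;

We look for a gap among the Betti vectors of complex threefolds, and then for a threefold in characteristic $p$ that falls into it.

A K\"ahler threefold with $b_1=2g\geq4$ and $b_2=2$ is fibered over a curve of genus $g$. If its smooth fibers have more cohomology than $\PP^2$, then $b_3\geq4g-2$. Otherwise they are projective planes or fake projective planes. In these two cases the singular fibers contribute nothing to $b_3$, and $b_3=2g$.

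In characteristic $p$, a smooth threefold can be fibered entirely in singular surfaces. Let $q\geq3$ be a power of $p$, let $a$ be a rational function on a curve $C$, and consider the family
\[
a\,w^q=x^q+xy^{q-1}+yz^{q-1}
\]
of surfaces in $\PP^3$. Where $a$ is finite and nonzero, the fiber is a purely inseparable cover of $\PP^2$, so it has the cohomology of $\PP^2$. At a zero of $a$, the fiber is a cone over a smooth plane curve of degree $q$, and it adds $(q-1)(q-2)$ to $b_3$.

We choose $C$ and $a$ so that the family has a smooth projective total space, with one more inseparable cover of $\PP^2$ over the pole of $a$. The genus $g$ of $C$ can be made arbitrarily large while $a$ keeps exactly $2q^2$ zeros. Then $b_3-2g$ is a positive constant, and $b_3$ lies in the gap for large $g$.

\subsection*{Origins of the techniques}\;

Our base curve carries an exact differential whose divisor is divisible by $q$. Such curves were studied by Tango \cite{Tango}. Raynaud \cite{Raynaud}, and Mukai \cite{Mukai} in higher dimensions, used them to build smooth varieties with everywhere singular fibers that violate Kodaira vanishing. We obtain smoothness by the same mechanism. The additional feature here is a bounded number of conical fibers.

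Restrictions on complex Betti vectors beyond the classical ones were found by Schreieder, who bounded $b_3$ in terms of $b_4$ for K\"ahler fourfolds with $b_2=1$ \cite{Schreieder}. The restriction that we need is deduced from theorems of Mori \cite{Mori}, Yau \cite{Yau}, and Calabi--Vesentini \cite{CV}.

\subsection*{Organization}\;

Three general lemmas are gathered in \S\ref{sec:prep}. The threefold $X$ is built in \S\ref{sec:X}, where we also compute its Betti vector. In \S\ref{sec:gap} we establish the gap over $\CC$ and deduce Theorem~\ref{thm:main}.

\subsection*{Notation}\;

We set $k=\overline{\FF}_p$. Cohomology means \'etale cohomology with coefficients in $\QQ_\ell$ over $k$, and singular cohomology with coefficients in $\QQ$ over $\CC$. Tate twists are suppressed. The irregularity of a possibly singular complex projective surface is the Hodge number $h^{1,0}$ of any smooth projective model.

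\section{Preparatory results}\label{sec:prep}

\subsection{Betti vectors and liftings}\;

A proper lift of a projective variety need not be projective. This difficulty disappears when $b_2=2$.

\begin{lemma}\label{lem:lift}
Let $X$ be a smooth projective variety over $k$ with $b_2(X)=2$. If $X$ lifts to characteristic $0$, then its Betti vector is that of a smooth complex projective variety.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be a lift over a discrete valuation ring $R$ with fraction field $K$. Being proper and flat with smooth special fiber, $\mathcal X$ is smooth over $R$. The variety $\mathcal X_{\overline K}$ is defined over a countable algebraically closed subfield of $\overline K$. Embedding that field in $\CC$, we get a smooth proper complex variety $M$ with the same Picard number as $\mathcal X_{\overline K}$. By smooth proper base change and the comparison theorem \cite[VI, \S4 and III, \S3]{Milne}, $M$ and $X$ have the same Betti vector. It remains to prove that $M$ is projective.

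The Hodge decomposition and Hodge symmetry hold for smooth proper complex varieties \cite[\S5]{Deligne68}. Moreover $h^{1,1}(M)>0$, because a prime divisor has positive degree on any curve that meets it and is not contained in it. Since $b_2(M)=2$, we get $h^{0,2}(M)=0$. The exponential sequence then shows that $M$ has Picard number $2$.

Replace $R$ by a discrete valuation ring dominating it in a suitable finite extension of $K$. We may then assume that $\mathcal X_K$ carries two line bundles with linearly independent classes in $H^2(\mathcal X_{\overline K},\QQ_\ell)$. They extend to the regular scheme $\mathcal X$, and their restrictions to $X$ have independent classes in $H^2(X)$. As $\rk\NS(X)\leq b_2(X)=2$, these restrictions span $\NS(X)\otimes\QQ$. Hence some line bundle on $\mathcal X$ is ample on $X$. It is ample on $\mathcal X$ by \cite[Th\'eor\`eme~4.7.1]{EGA}, so $M$ is projective.
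\end{proof}

\subsection{Cohomology of inseparable covers and cones}\;

The following two kinds of surfaces will be the fibers of $X$.

\begin{lemma}\label{lem:fibers}
Let $q$ be a power of $p$, let $S\subset\PP^3_k$ be a surface of degree $q$, and let $\xi\in H^2(S)$ be the hyperplane class.
\begin{enumerate}
\item If $S$ has an equation $x_0^q=P(x_1,x_2,x_3)$, then $1,\xi,\xi^2$ is a basis of $H^*(S)$.
\item If $S$ is the cone over a smooth plane curve $\Gamma$, then $1,\xi,\xi^2$ is a basis of the even-degree cohomology of $S$. Furthermore, $H^1(S)=0$ and $\dim H^3(S)=(q-1)(q-2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), the projection $(x_1:x_2:x_3)\colon S\to\PP^2$ is finite, radicial and surjective. It therefore induces an isomorphism on \'etale cohomology.

In case (2), the complement $S^\circ$ of the vertex is an $\mathbb A^1$-bundle over $\Gamma$. For $i\geq1$ we obtain
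\[
H^i(S)\cong H^i_c(S^\circ)\cong H^{i-2}(\Gamma).
\]
The genus of $\Gamma$ is $(q-1)(q-2)/2$, and $\xi^2\neq0$ because it has degree $q$.
\end{proof}

\subsection{Complex threefolds fibered over a curve}\label{subsec:fibered}\;

Let $M$ be a smooth complex projective threefold, and let $\pi\colon M\to B$ be a surjective morphism with connected fibers onto a smooth curve of genus $g$. Let $j\colon U\hookrightarrow B$ be the open set over which $\pi$ is smooth, and put $V^i:=(R^i\pi_*\QQ)|_U$.

By the decomposition theorem \cite[Th\'eor\`eme~6.2.5]{BBD}, $R\pi_*\QQ$ is the direct sum of the complexes $j_*V^i[-i]$ and of a complex supported on $B\setminus U$. Writing $S^n$ for the $n$-th cohomology group of the latter, we have
\begin{equation}\label{eq:decomp}
H^n(M)\cong S^n\oplus\bigoplus_iH^{n-i}(B,j_*V^i).
\end{equation}

\begin{lemma}\label{lem:fibered}
In this situation:
\begin{enumerate}
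\item Every $\QQ$-local system $V$ on $U$ satisfies $\dim H^1(B,j_*V)\geq(2g-2)\rk V$.
\item If all irreducible components of all fibers of $\pi$ have irregularity zero, then $S^3=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stalks of $j_*V$ on $B\setminus U$ have dimension at most $\rk V$. Therefore $\chi(B,j_*V)\leq(2-2g)\rk V$, which gives (1).

The summand $S^3$ restricts to zero on $\pi^{-1}(U)$. Let $\widetilde D_1,\dots,\widetilde D_r$ be resolutions of the components of $\pi^{-1}(B\setminus U)$. By \cite[Corollaire~8.2.8]{HodgeIII}, the kernel of $H^3(M)\to H^3(\pi^{-1}(U))$ is the sum of the images of the Gysin maps $H^1(\widetilde D_i)\to H^3(M)$. Under the hypothesis of (2), each $H^1(\widetilde D_i)$ vanishes.
\end{proof}

\section{The threefold $X$}\label{sec:X}

In this section we construct, in characteristic $p$, threefolds with $b_2=2$ for which $b_3-b_1$ is positive and stays fixed as $b_1$ grows.

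\subsection{The base curve}\;

Choose a power $q\geq3$ of $p$ and an integer $h\geq2q-1$. Put
\[
e:=(q-1)h-2,\qquad \kappa:=(q-1)e-2,\qquad n:=(q-1)^2h.
\]
These integers are positive, and
\begin{equation}\label{eq:n}
n=\kappa+2q.
\end{equation}
Let $C^\circ$ be the affine plane curve
\begin{equation}\label{eq:curve}
u^q-u=t^{qe-1}.
\end{equation}
The function $t$ makes $C^\circ$ a finite \'etale cover of $\mathbb A^1$ of degree $q$. In particular, $C^\circ$ is smooth and $dt$ has no zero on it. Let $C$ be its smooth compactification, and define
\[
a:=t^{2q}+t,\qquad s:=u/t^e,\qquad \rho:=t^2+s^{-1}.
\]

\begin{lemma}[The function $a$]\label{lem:curve}
The curve $C$ is irreducible, and $C\setminus C^\circ$ is a single point $\infty$, at which $s$ is a uniformizer. Moreover:
\begin{enumerate}
\item On $C^\circ$, the form $da$ has no zero, and the function $a$ has exactly $2q^2$ zeros.
\item There are units $\varepsilon,\eta$ of $\OO_{C,\infty}$, defined over $\FF_p$, such that
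\begin{equation}\label{eq:expansion}
a=\rho^q+\varepsilon s^{q\kappa+1},\qquad \rho=\eta s^{-2q}.
\end{equation}
\item The genus $g$ of $C$ satisfies $2g-2=q\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a pole of $t$, equation \eqref{eq:curve} gives $q\ord(u)=(qe-1)\ord(t)$. Hence $q$ divides $\ord(t)$. Since $t$ has degree $q$, it has only one pole $\infty$, the curve $C$ is irreducible, and
\[
\ord_\infty(t)=-q,\qquad\ord_\infty(u)=-(qe-1),\qquad\ord_\infty(s)=1.
\]

The polynomial $T^{2q}+T$ has derivative $1$. Thus $da=dt$, and the polynomial has $2q$ distinct roots. Each root has $q$ preimages in $C^\circ$. This proves (1).

Multiplying \eqref{eq:curve} by $t/u^q$, we find
\[
t=s^{-q}+tu^{1-q}.
\]
The last term has order $(q-1)(qe-1)-q=q\kappa+1$ at $\infty$, so it equals $\varepsilon s^{q\kappa+1}$ for a unit $\varepsilon$. Adding $t^{2q}$ gives the first identity in \eqref{eq:expansion}. The second holds because $t^2$ has a pole of order $2q$, while $s^{-1}$ has a simple pole.

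Finally, $dt=d(\varepsilon s^{q\kappa+1})$ has order $q\kappa$ at $\infty$, and it has no other zero or pole. This proves (3).
\end{proof}

\subsection{Construction of $X$}\;

Consider the form
\[
\Phi:=a\,w^q-x^q-xy^{q-1}-yz^{q-1}
\]
on $C^\circ\times\PP^3$, where $(w:x:y:z)$ are the coordinates of $\PP^3$.

To extend its zero locus over $\infty$, choose an open neighborhood $C^\infty$ of $\infty$, defined over $\FF_p$, on which $\varepsilon$ and $\eta$ are units and $s$ is a regular function vanishing only at $\infty$. Give $C^\infty\times\PP^3$ the coordinates $(v:w':y':z')$. The substitution
\begin{equation}\label{eq:gluing}
v=\rho w-x,\qquad w'=s^\kappa w,\qquad y'=s^{-(q-1)h}y,\qquad z'=s^hz
\end{equation}
is linear and invertible over $C^\circ\cap C^\infty$. It glues the two products to a $\PP^3$-bundle $\PP(\mathcal E)\to C$, where $\mathcal E$ is the vector bundle with bases $w,x,y,z$ on $C^\circ$ and $v,w',y',z'$ on $C^\infty$.

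We now rewrite $\Phi$ in the second chart. By \eqref{eq:n} and \eqref{eq:expansion},
\begin{align*}
a\,w^q-x^q&=v^q+\varepsilon s\,w'^q,& x&=s^{-n}(\eta w'-s^nv),\\
y^{q-1}&=s^ny'^{q-1},& yz^{q-1}&=y'z'^{q-1}.
\end{align*}
Therefore
\begin{equation}\label{eq:infinity}
\Phi=v^q+\varepsilon s\,w'^q-(\eta w'-s^nv)\,y'^{q-1}-y'z'^{q-1}.
\end{equation}
All coefficients in \eqref{eq:infinity} are regular on $C^\infty$, so $\Phi$ is a section of $\OO_{\PP(\mathcal E)}(q)$. It does not vanish identically on any fiber. Define
\[
f\colon X:=\{\Phi=0\}\longrightarrow C.
\]
The scheme $X$ is projective, has pure dimension three, and is defined over $\FF_p$.

\begin{lemma}[Smoothness]\label{lem:smooth}
The scheme $X$ is smooth over $k$.
\end{lemma}

\begin{proof}
Suppose first that $X$ has a singular point over $C^\circ$. We have
\begin{equation}\label{eq:partials}
\frac{\partial\Phi}{\partial x}=-y^{q-1},\qquad
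\frac{\partial\Phi}{\partial y}=xy^{q-2}-z^{q-1}.
\end{equation}
Since $q\geq3$, the vanishing of these two derivatives forces $y=z=0$. The derivative of $\Phi$ along the base is $w^q\,da$, so $w=0$ by Lemma~\ref{lem:curve}(1). Then $\Phi=0$ gives $x=0$, which is impossible.

Suppose next that $X$ has a singular point over $\infty$, where $s=0$. At that point, \eqref{eq:infinity} gives
\[
\frac{\partial\Phi}{\partial w'}=-\eta y'^{q-1},\qquad
\frac{\partial\Phi}{\partial y'}=\eta w'y'^{q-2}-z'^{q-1}.
\]
Hence $y'=z'=0$, and then $\Phi=0$ gives $v=0$. The derivative of $\Phi$ with respect to $s$ at this point is $\varepsilon(\infty)w'^q$. Thus $w'=0$ as well, which is again impossible.
\end{proof}

\subsection{The Betti vector of $X$}\;

\begin{proposition}\label{prop:betti}
The threefold $X$ is connected, and its Betti vector is
\[
\bigl(1,\ 2g,\ 2,\ 2g+2q^2(q-1)(q-2),\ 2,\ 2g,\ 1\bigr),
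\]
where $2g-2=q(q-1)^2h-2q^2$.
\end{proposition}

\begin{proof}
The formula for $g$ follows from Lemma~\ref{lem:curve}(3) and \eqref{eq:n}.

We first identify the closed fibers of $f$. Over a point of $C^\circ$ where $a\neq0$, the fiber is of the form in Lemma~\ref{lem:fibers}(1). The same is true of the fiber over $\infty$, whose equation is
\[
v^q=\eta(\infty)\,w'y'^{q-1}+y'z'^{q-1}.
\]
Over each of the $2q^2$ zeros of $a$, the fiber is the cone over the plane curve
\[
\Gamma\colon\ x^q+xy^{q-1}+yz^{q-1}=0.
\]
By \eqref{eq:partials}, a singular point of $\Gamma$ would satisfy $y=z=0$, but $(1:0:0)\notin\Gamma$. So $\Gamma$ is smooth, and Lemma~\ref{lem:fibers}(2) applies.

Let $\xi=c_1(\OO_{\PP(\mathcal E)}(1)|_X)$. For $i=0,1,2$, the class $\xi^i$ defines a map $\QQ_\ell\to R^{2i}f_*\QQ_\ell$. By proper base change and Lemma~\ref{lem:fibers}, these three maps are isomorphisms, and $R^1f_*\QQ_\ell=0$. The sheaf $R^3f_*\QQ_\ell$ is supported at the zeros of $a$, where its stalks have dimension $(q-1)(q-2)$.

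Consider the Leray spectral sequence $E_2^{i,j}=H^i(C,R^jf_*\QQ_\ell)$. The row $j=1$ and the columns $i\geq3$ vanish, so no nonzero differential involves a term of total degree at most $2$. It follows that
\[
b_0(X)=1,\qquad b_1(X)=2g,\qquad b_2(X)=2.
\]
By Lemma~\ref{lem:smooth} and Poincar\'e duality, this also determines $b_4$, $b_5$ and $b_6$. Computing the Euler characteristic of $X$ from its Betti numbers and from the $E_2$-page, we get
\[
6-4g-b_3(X)=3(2-2g)-2q^2(q-1)(q-2).
\]
This gives the stated value of $b_3(X)$.
\end{proof}

\begin{remark}
For $q=3$ and $h=5$, the base curve is $u^3-u=t^{23}$, of genus $22$, and we obtain the vector $(1,44,2,80,2,44,1)$. Its alternating sum is $-162$. This can be checked with Chern classes. From \eqref{eq:gluing} we read off $\deg\mathcal E=(q-2)h-\kappa=-9$. For a smooth member of $|\OO_{\PP(\mathcal E)}(3)|$, adjunction gives $c_3=9(2-2g)-24\deg\mathcal E=-162$.
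\end{remark}

\section{The gap over $\CC$}\label{sec:gap}

We now work over the complex numbers. The purpose of this section is to rule out the vectors of Proposition~\ref{prop:betti}, by means of the following statement.

\begin{proposition}[The gap]\label{prop:gap}
Let $M$ be a compact connected K\"ahler threefold with $b_1(M)=2g\geq4$ and $b_2(M)=2$. Then either $b_3(M)=2g$ or $b_3(M)\geq4g-2$.
\end{proposition}

We first treat fibrations whose smooth fibers have the Betti numbers of $\PP^2$, and then reduce to that case.

\subsection{Surfaces with the Betti numbers of $\PP^2$}\label{subsec:planes}\;

Let $F$ be a smooth complex projective surface with $b_1(F)=0$ and $b_2(F)=1$. Then $\chi(\OO_F)=1$ and $c_2(F)=3$, so Noether's formula gives $K_F^2=9$. Since $F$ has Picard number one, either $-K_F$ or $K_F$ is ample. In the first case $F\cong\PP^2$.

In the second case $F$ is called a fake projective plane. It satisfies $c_1^2=3c_2$, so by Yau's theorem \cite{Yau} it is a quotient of the complex $2$-ball. We will use three consequences. The group $\Aut(F)$ is finite, because $K_F$ is ample. The bundle $\Omega^1_F$ is ample, because the ball has negative bisectional curvature. Lastly, $H^1(F,T_F)=0$ by the rigidity theorem of Calabi and Vesentini \cite{CV}.

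The next lemma is known in a more precise form \cite{Keum}. The part we need has a short proof.

\begin{lemma}\label{lem:fixed}
A nontrivial automorphism $\sigma$ of a fake projective plane $F$ has finitely many fixed points.
\end{lemma}

\begin{proof}
Since $\sigma$ has finite order, its fixed locus is smooth. Suppose that this locus has a one-dimensional component $D$. The eigenspace decomposition for $\sigma$ splits $\Omega^1_F|_D$ as $\Omega^1_D\oplus\OO_D(-D)$. A direct summand of an ample bundle is ample, so $D^2<0$. This is impossible on a surface of Picard number one.
\end{proof}

\subsection{The singular fibers}\;

\begin{lemma}[No irregular components]\label{lem:regular}
Let $\pi\colon M\to B$ be as in \S\ref{subsec:fibered}. Assume that $b_2(M)=2$, and that the smooth fibers of $\pi$ have $b_1=0$ and $b_2=1$. Then every irreducible component of every fiber of $\pi$ has irregularity zero.
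\end{lemma}

\begin{proof}
Let $H$ be an ample divisor and $F$ a smooth fiber. Their classes form a basis of $H^2(M)$, so $K_M\equiv\lambda H+\mu F$ with $\lambda,\mu\in\QQ$. As $K_F^2=9$, we have $\lambda\neq0$.

If $\lambda<0$, then $\pi$ is the contraction of a $K_M$-negative extremal ray, and its general fiber is $\PP^2$. By Mori's classification of extremal contractions of smooth threefolds \cite[Theorem~3.5]{Mori}, such a contraction is a $\PP^2$-bundle. The lemma follows in this case.

Assume from now on that $\lambda>0$. Then $K_M$ is $\pi$-ample, and the smooth fibers are fake projective planes. We first construct another smooth model of $M$ that satisfies the conclusion of the lemma.

Since each smooth fiber is rigid, $\pi^{-1}(U)\to U$ is analytically locally trivial with fiber $F$. The scheme of $U$-isomorphisms from $F\times U$ to $\pi^{-1}(U)$ is therefore a finite \'etale $\Aut(F)$-torsor over $U$. Let $U'$ be one of its connected components, let $G\subset\Aut(F)$ be the stabilizer of $U'$, and let $B'$ be the smooth compactification of $U'$. The group $G$ acts faithfully on both $F$ and $B'$, and $M$ is birational over $B=B'/G$ to
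\[
Y:=(F\times B')/G.
\]
By Lemma~\ref{lem:fixed}, only finitely many points of $F\times B'$ have a nontrivial stabilizer. Each stabilizer is cyclic, because it fixes a point of $B'$. Thus $Y$ has only isolated cyclic quotient singularities. These are toric, so there is a resolution $\widetilde Y\to Y$ whose exceptional divisors are toric surfaces \cite[\S2.2 and \S2.6]{Fulton}. A component of a fiber of $\widetilde Y\to B$ is then either rational or birational to a quotient of $F$. In both cases it has irregularity zero.

It remains to show that each component of a fiber of $\pi$ is birational to a component of a fiber of $\widetilde Y\to B$. Choose a smooth projective threefold $W$ with birational morphisms $\alpha\colon W\to M$ and $\beta\colon W\to\widetilde Y$ over $B$, and write
\[
K_W=\alpha^*K_M+E_\alpha=\beta^*K_{\widetilde Y}+E_\beta.
\]
Because $M$ and $\widetilde Y$ are smooth, $E_\alpha$ and $E_\beta$ are effective. Their components are exactly the exceptional prime divisors of $\alpha$ and of $\beta$, respectively.

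The curves contracted by $\beta$ lie over points of $B$, and $K_M$ is $\pi$-ample. Hence
\[
-(E_\alpha-E_\beta)\equiv\alpha^*K_M-\beta^*K_{\widetilde Y}
\]
is $\beta$-nef. Moreover, $\beta_*(E_\alpha-E_\beta)=\beta_*E_\alpha$ is effective. The negativity lemma \cite[Lemma~3.39]{KM} states that a Cartier divisor $D$ on $W$ is effective if $-D$ is $\beta$-nef and $\beta_*D$ is effective. We conclude that $E_\alpha\geq E_\beta$.

So every prime divisor contracted by $\beta$ is also contracted by $\alpha$. In particular, $\beta$ does not contract the strict transform of a component of a fiber of $\pi$. It therefore maps this strict transform birationally onto a component of a fiber of $\widetilde Y\to B$, as required.
\end{proof}

\subsection{The obstruction}\;

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Since $h^{1,1}(M)\geq1$ and $b_2(M)=2$, we have $h^{2,0}(M)=0$. By Kodaira's embedding theorem, $M$ is projective. The wedge product of any two holomorphic $1$-forms on $M$ vanishes, so the image of the Albanese map is a curve. Let $\pi\colon M\to B$ be the fibration given by the Stein factorization. Every holomorphic $1$-form on $M$ is pulled back from $B$, so $B$ has genus $g$.

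We use the notation of \S\ref{subsec:fibered}. We have $V^0=\QQ$, and an ample class gives a splitting $V^2=\QQ\oplus V'$. By \eqref{eq:decomp}, $H^2(M)$ contains
\[
H^2(B,\QQ)\oplus H^1(B,j_*V^1)\oplus H^0(B,\QQ).
\]
As $b_2(M)=2$, the middle term vanishes. Since $g\geq2$, Lemma~\ref{lem:fibered}(1) gives $V^1=0$. Then $V^3=0$ by duality on the smooth fibers. In degree three, \eqref{eq:decomp} now reads
\[
b_3(M)=2g+\dim H^1(B,j_*V')+\dim S^3.
\]

If $V'\neq0$, then Lemma~\ref{lem:fibered}(1) gives $b_3(M)\geq4g-2$. If $V'=0$, then the smooth fibers have $b_1=0$ and $b_2=1$. In that case Lemmas~\ref{lem:regular} and~\ref{lem:fibered}(2) give $S^3=0$, so $b_3(M)=2g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the threefold of \S\ref{sec:X}. By Proposition~\ref{prop:betti}, it has $b_1=2g$, $b_2=2$ and $b_3>2g$. Since $h\geq2q-1$ and $q\geq3$, we also have
\begin{align*}
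(4g-2)-b_3(X)&=q(q-1)^2h-2q^2-2q^2(q-1)(q-2)\\
&\geq q(q^2-2q-1)>0.
\end{align*}
Thus $2g<b_3(X)<4g-2$, and in particular $g\geq2$.

A compact K\"ahler manifold with this Betti vector would be connected of dimension three, contradicting Proposition~\ref{prop:gap}. By Lemma~\ref{lem:lift}, no smooth projective variety over $k$ with this Betti vector lifts to characteristic $0$. Different values of $h$ give different values of $g$, and hence infinitely many Betti vectors.
\end{proof}

The zeta function of a smooth projective variety over a finite field determines its Betti vector \cite{WeilI}. Applying this to the model of $X$ over $\FF_p$, we obtain:

\begin{corollary}\label{cor:zeta}
Over every finite field there is a smooth projective threefold such that no smooth projective variety with the same zeta function lifts to characteristic $0$, even after base change to the algebraic closure.
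\end{corollary}

\begin{remark}\label{rem:surfaces}
Dimension three is minimal. The case of curves is clear. Let $S$ be a smooth projective surface over $k$, with $b_1(S)=2g$. If $b_2(S)\geq2$, then $S$ has the Betti vector of a blow-up of a complex ruled surface over a curve of genus $g$.

If $b_2(S)=1$, then $g=0$, and $S$ has the Betti vector of $\PP^2$. Indeed, if $g>0$, hard Lefschetz provides $\alpha,\beta\in H^1(S)$ with $\alpha\beta\neq0$. The class $\alpha\beta$ has square zero, so it is not a multiple of an ample class, and $b_2(S)\geq2$.

We do not know whether Question~\ref{q:main} has a negative answer in dimension greater than three, or for simply connected varieties.
\end{remark}

\begin{thebibliography}{vDdB21b}

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[CV60]{CV} E.~Calabi and E.~Vesentini, \emph{On compact, locally symmetric K\"ahler manifolds}, Ann. of Math. \textbf{71} (1960).

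\bibitem[Del68]{Deligne68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968).

\bibitem[Del74a]{WeilI} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974).

\bibitem[Del74b]{HodgeIII} P.~Deligne, \emph{Th\'eorie de Hodge. III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[Del80]{WeilII} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[vDdB21a]{vDdB-Hodge} R.~van Dobben de Bruyn, \emph{The Hodge ring of varieties in positive characteristic}, Algebra Number Theory \textbf{15} (2021).

\bibitem[vDdB21b]{vDdB-dominate} R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that lifts}, Duke Math. J. \textbf{170} (2021).

\bibitem[ESS23]{ESS} H.~Esnault, V.~Srinivas, and J.~Stix, \emph{An obstruction to lifting to characteristic $0$}, Algebr. Geom. \textbf{10} (2023).

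\bibitem[Ful93]{Fulton} W.~Fulton, \emph{Introduction to toric varieties}, Ann. of Math. Stud. 131, Princeton University Press, 1993.

\bibitem[Gro61]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique. III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem[Hir99]{Hirokado} M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic $3$}, Tohoku Math. J. \textbf{51} (1999).

\bibitem[HZ26]{HZ} R.~Hu and S.~Zhang, \emph{Non-liftable varieties via \'etale cohomology rings}, arXiv:2607.18588.

\bibitem[Keu08]{Keum} J.~Keum, \emph{Quotients of fake projective planes}, Geom. Topol. \textbf{12} (2008).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, Cambridge University Press, 1998.

\bibitem[Mil80]{Milne} J.~S.~Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

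\bibitem[Mor82]{Mori} S.~Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. \textbf{116} (1982).

\bibitem[Muk13]{Mukai} S.~Mukai, \emph{Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics}, Kyoto J. Math. \textbf{53} (2013).

\bibitem[P\'al26]{Pal} A.~P\'al, \emph{A signature theorem in positive characteristic}, arXiv:2612.48657.

\bibitem[Ray78]{Raynaud} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in C.~P.~Ramanujam, a tribute, Springer, 1978.

\bibitem[Sch15]{Schreieder} S.~Schreieder, \emph{On the construction problem for Hodge numbers}, Geom. Topol. \textbf{19} (2015).

\bibitem[Ser58]{Serre58} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

\bibitem[Ser61]{Serre61} J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives en caract\'eristique $p$ non relevables en caract\'eristique z\'ero}, Proc. Nat. Acad. Sci. U.S.A. \textbf{47} (1961).

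\bibitem[Sim04]{Simpson} C.~Simpson, \emph{The construction problem in K\"ahler geometry}, in Different faces of geometry, Kluwer/Plenum, 2004.

\bibitem[Tan72]{Tango} H.~Tango, \emph{On the behavior of extensions of vector bundles under the Frobenius map}, Nagoya Math. J. \textbf{48} (1972).

\bibitem[Yau77]{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977).

\end{thebibliography}

\end{document}
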